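\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sl}{\mathscr{S}_f}
\newcommand{\FT}{\mathrm{FT}_p}
\newcommand{\KL}{\mathrm{KL}_k}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
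\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\operatorname{ev}}

\title[Feigin--Tipunin algebras in arbitrary rank]{Quasi-lisse extensions of $\W$-algebras \`a la Feigin--Tipunin in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Feigin--Tipunin extension $\FT(\g,f)$ of the $\W$-algebra $\W^k(\g,f)$ at $k=-h^\vee+1/p$, for any simple Lie algebra $\g$, any nilpotent element $f$ and any positive multiple $p$ of the lacing number. We prove that it is simple and finitely strongly generated, and that its associated variety is the nilpotent Slodowy slice at $f$. For $f=0$ this gives quasi-lisse vertex algebras whose associated variety is the nilpotent cone, as expected by Creutzig, Nakatsuka and Sugimoto. For principal $f$ it proves the $C_2$-cofiniteness conjecture for the higher rank triplet algebras $\W(p)_Q$. We also classify the simple $\W(p)_Q$-modules.
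\end{abstract}

\maketitle

\section{Introduction}

The logarithmic Kazhdan--Lusztig correspondence predicts that certain non-semisimple vertex operator algebras (VOAs) have the same braided tensor categories of modules as quantum groups at roots of unity \cite{FGST}. Any statement of this kind rests on a finiteness property of the VOA. Zhu's $C_2$-cofiniteness ensures that there are finitely many simple modules and that the module category carries a braided tensor structure \cite{Z,Hu}. For extensions of affine vertex algebras at non-integrable levels, its natural substitute is the quasi-lisse property \cite{AK}. Both conditions are hard to verify in non-semisimple examples.

The basic example is the triplet algebra $\W(p)$, whose $C_2$-cofiniteness and simple modules were established in \cite{AM1}. Feigin and Tipunin \cite{FT} introduced higher rank analogues $\W(p)_Q$ as global sections of bundles of lattice VOAs over flag varieties. For simply-laced $\g$, Sugimoto identified them with kernels of screening operators. He also proved cohomology vanishing and simplicity for $p\geq h-1$, where $h$ is the Coxeter number \cite{Su1,Su2}. Li and Sugimoto \cite{LS} extended these results to all $\g$, under a similar bound. The $C_2$-cofiniteness of $\W(p)_Q$ is a long-standing conjecture, see \cite{AM2}, and it is a hypothesis in Lentner's conditional proof of the correspondence \cite{Le}. To our knowledge, beyond rank one it was known only in degenerate cases with another free field description, such as even symplectic fermions \cite{Ab,FL}.

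Creutzig, Nakatsuka and Sugimoto \cite{CNS} proposed to approach the conjecture through the affine analogue $\FT(\g)$. They proved that $\FT(\sll_2)$, studied earlier in \cite{ACGY}, is finitely strongly generated and has the nilpotent cone as its associated variety. In \cite[\S1.2]{CNS} they expect the same in every rank, and they expect the extensions of the other $\W$-algebras to arise by BRST reduction. We prove these statements.

\subsection{Main results}
Let $\g$ be a simple Lie algebra with root lattice $Q$, weight lattice $P$ and lacing number $r^\vee$. Let $G$ be the simply connected group and $B$ its lower Borel subgroup. Fix $p\in r^\vee\Z_{\geq1}$, which is exactly the condition for $\sqrt pQ$ to be an even lattice, and put $k=-h^\vee+1/p$. For a nilpotent element $f$, the Wakimoto realization embeds $\W^k(\g,f)$ into $M^f\otimes V_{\sqrt pQ}$, where $M^f$ is a $\beta\gamma$-system, and the screening operators define a $B$-action. We consider
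\[
\FT(\g,f)=H^0\big(G\times_B(M^f\otimes V_{\sqrt pQ})\big).
\]
The extreme cases are $\FT(\g)=\FT(\g,0)$ and $\W(p)_Q=\FT(\g,f_{\mathrm{prin}})$. Let $\cN\subset\g$ be the nilpotent cone and $\Sl$ the Slodowy slice at $f$.

\begin{thmA}[Theorems \ref{thm:gen}, \ref{thm:var}]
For all $\g$, $p$ and $f$, the vertex algebra $\FT(\g,f)$ is finitely strongly generated and
\[
X_{\FT(\g,f)}\simeq\cN\cap\Sl .
\]
Thus it is quasi-lisse. In particular, $X_{\FT(\g)}\simeq\cN$ and $\W(p)_Q$ is $C_2$-cofinite.
\end{thmA}

The case $\g=\sll_2$, $f=0$ is \cite[Theorem A]{CNS}. The proofs in rank one use explicit relations among strong generators, and our argument avoids them. We evaluate a $G$-invariant two-point function at a point $y\in\Sl$. The free field realization writes the result as a sum of exponentials $e^{p\alpha(y_s)z}$, where $y_s\in\h$ is conjugate to the semisimple part of $y$. The coefficients cannot cancel, since their leading terms are positive integers. If $y$ lies in the associated variety, the same function is a polynomial in $z^{-1}$. This forces $y_s=0$.

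The argument needs the following structure theorem. Here $L(\lambda)$ is the simple $G$-module and $\mathbb V^k(\lambda)$ the Weyl module of highest weight $\lambda$, and $H_f$ is the BRST reduction.

\begin{thmB}[Theorems \ref{thm:van}, \ref{thm:BRST}, \ref{thm:simple}]
For all $\g$, $p$ and $f$, the bundle $G\times_B(M^f\otimes V_{\sqrt pQ})$ has no higher cohomology, and
\[
\FT(\g,f)\simeq H^0_f(\FT(\g))\simeq\bigoplus_{\lambda\in P_+\cap Q}L(\lambda)\otimes H^0_f(\mathbb V^k(\lambda)).
\]
This vertex algebra is simple, and so are the $\W^k(\g,f)$-modules $H^0_f(\mathbb V^k(\lambda))$ in the sum.
\end{thmB}

For $\W(p)_Q$ this removes the lower bounds on $p$ in \cite{Su1,Su2,LS}. Finally, we apply the same two-point function to Zhu's algebra. Put $d_i=p(\alpha_i,\alpha_i)/2$ for each simple root $\alpha_i$.

\begin{thmC}[Theorem \ref{thm:class}]
The VOA $\W(p)_Q$ has exactly $|P/Q|\prod_i d_i$ simple modules; for simply-laced $\g$ this number is $|P/Q|\,p^{\operatorname{rank}\g}$. Each of them is a subquotient of a simple $V_{\sqrt pQ}$-module.
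\end{thmC}

Theorem \ref{thm:class} also lists these modules by their highest weights.

\subsection{Outlook}
By Theorem A and \cite{Hu}, the grading-restricted generalized $\W(p)_Q$-modules form a finite braided monoidal category. By Theorem C it has the number of simple objects predicted by the logarithmic Kazhdan--Lusztig correspondence. We do not prove the correspondence itself. The remaining hypotheses of \cite{Le}, rigidity and an equality of Frobenius--Perron and asymptotic dimensions, are not addressed here. Neither are the weight modules of $\FT(\g)$ in higher rank.

\subsection*{Organization of the paper}
\S\ref{sec:setup} defines $\FT(\g,f)$ and states the results we use on Wakimoto modules and BRST reduction. \S\ref{sec:rank1} treats a single screening operator. Theorems B, A and C are proved in \S\ref{sec:main}, \S\ref{sec:var} and \S\ref{sec:mod}, in this order.

\section{Extension of affine vertex algebras and $\W$-algebras}\label{sec:setup}

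We identify $\g\simeq\g^*$ and $\h\simeq\h^*$ by the invariant form for which long roots have norm $2$. Write $B=T\ltimes N_-$, $\Gamma=P_+\cap Q$ and $\lambda_i=(\lambda,\alpha_i^\vee)$. The Weyl group $W$ has simple reflections $\sigma_i$, and $w\cdot\lambda=w(\lambda+\rho)-\rho$. Note that $d_i\in\Z_{\geq1}$.

We write $\wt a$ for the conformal weight and $\int dz$ for the residue at $z=0$. For a module $E$ over a vertex algebra $V$, let $C_2(E)$ be the span of the vectors $a_{(-n)}u$ with $a\in V$, $u\in E$, $n\geq2$. The associated variety $X_V$ is the variety of characters of the Poisson algebra $R_V=V/C_2(V)$.

\subsection{Equivariant VOA bundles}
Let $\pi$ be the Heisenberg vertex algebra of $\h$ and $\pi_\mu$ its Fock module with top vector $e^\mu$. Let $M$ be the $\beta\gamma$-system with generators $\beta_\alpha,\gamma_\alpha$ ($\alpha>0$) of conformal weights $1,0$. Set
\[
\A=M\otimes V_{\sqrt pQ}=\bigoplus_{\lambda\in Q}\A_\lambda,\qquad \A_\lambda=M\otimes\pi_{-\sqrt p\lambda}.
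\]
We recall the Wakimoto realization, see \cite{FF1} and \cite[Chapters 6, 7]{Fr}. It is a homomorphism $V^k(\g)\to\A_0$ of the form
\begin{equation}\label{eq:wak}
e_\alpha\mapsto\beta_\alpha+\cdots,\qquad h\mapsto-\tfrac1{\sqrt p}h+\cdots,\qquad e_{-\alpha}\mapsto\cdots\qquad(\alpha>0,\ h\in\h),
\end{equation}
where each omitted term contains a factor $\gamma_\eta$ or $\partial\gamma_\eta$. The currents of $\n_+$ lie in $M$ and are given by the vector fields of left translations on $N_+$, with coordinates $\gamma_\alpha$. The Sugawara vector is a conformal vector of $\A$. The module $\A_\lambda$ has the character of the affine Verma module of highest weight $\lambda$, with lowest conformal weight
\[
\Delta_\lambda=\tfrac p2(\lambda,\lambda+2\rho).
\]
Right translations give currents $e_\alpha^R\in M$, which generate an affine vertex algebra of $\n_+$ at level zero. Each $e^R_\alpha$ is $\pm\beta_\alpha$ plus a combination of the $\beta_\eta$, $\eta>\alpha$, with coefficients polynomial in the $\gamma$'s. The screening operators
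\[
\cQ_i=\int Y(S_i,z)\,dz,\qquad S_i=e^R_{\alpha_i}\otimes e^{\sqrt p\alpha_i},
\]
are derivations of $\A$ which annihilate the image of $V^k(\g)$. Hence they commute with its action.

\begin{lemma}\label{lem:B}
Let $T$ act on $\A_\lambda$ with weight $\lambda$, and let the Chevalley generators of $\n_-$ act by the $\cQ_i$. This defines a rational action of $B$ on $\A$ by automorphisms.
\end{lemma}

\begin{proof}
For $i\neq j$ put $n=1-(\alpha_j,\alpha_i^\vee)$ and $\eta=n\alpha_i+\alpha_j=-\sigma_i\sigma_j\cdot0$. The vector $\cQ_i^nS_j$ has conformal weight one, and $\Delta_{-\eta}=0$. Its first tensor factors therefore have conformal weight at most one. They also have $\h$-weight $\eta$ and lie in the subalgebra generated by the $e^R_\alpha$. Since $\eta$ is not a root, $\cQ_i^nS_j=0$. Taking zero modes gives the Serre relations. The action integrates because it preserves the joint eigenspaces of $L_0$ and $\h\subset\widehat\g$, which are finite-dimensional.
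\end{proof}

For a rational $B$-module $E$, evaluation at the identity is a $B$-map $\ev\colon H^0(G\times_BE)=(\C[G]\otimes E)^B\to E$. By Bott's formula \cite{Bo},
\begin{equation}\label{eq:bott}
H^j(G\times_BE)\simeq\bigoplus_{\lambda\in P_+}L(\lambda)\otimes H^j(C_\lambda(E)),\qquad C^j_\lambda(E)=\Hom_T(\textstyle\bigwedge^j\n_-\otimes L(\lambda),E),
\end{equation}
with the Chevalley--Eilenberg differential. In degree zero,
\begin{equation}\label{eq:H0}
H^0(C_\lambda(E))=\Hom_B(L(\lambda),E)=\{u\in E_\lambda\mid\cQ_i^{\lambda_i+1}u=0\text{ for all }i\},
\end{equation}
where $\cQ_i$ again denotes the action of the $i$-th generator of $\n_-$.

\subsection{$\W$-algebras}
Choose an $\sll_2$-triple $(e,2x_0,f)$ with $x_0\in\h$ dominant, so that $(\alpha_i,x_0)\in\{0,\frac12,1\}$ and $\Sl=f+\g^e$. Let $\g_{>0}\subset\n_+$ be the positive part of the $x_0$-grading. The BRST reduction $H^\bullet_f(E)$ of a $V^k(\g)$-module $E$ is the cohomology of $E\otimes F_{\mathrm{gh}}$, where $F_{\mathrm{gh}}$ consists of the charged and neutral ghosts \cite{FF2,KW}. The differential involves only the currents $u\in\g_{>0}$, and we normalize it to impose the constraints $u=(f,u)$.

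The algebra $\W^k(\g,f)=H^0_f(V^k(\g))$ is $\frac12\Z_{\geq0}$-graded and is strongly generated by finitely many vectors of positive conformal weight \cite{KW}. Let $\KL$ be the category of $\g$-integrable modules in the category $\mathcal O$ at level $k$. We use the following two results.

\begin{enumerate}
\item[(R1)] (\cite[\S4]{Ar2}) For $E\in\KL$ we have $H^j_f(E)=0$ for $j\neq0$. If $E$ is finitely generated, then
\[
H^0_f(E)/C_2(H^0_f(E))\simeq (E/C_2(E))\otimes_{\C[\g^*]}\C[\Sl].
\]
In particular $X_{\W^k(\g,f)}=\Sl$.
\item[(R2)] (\cite{FF2}, \cite[\S4]{Ge}) We have $H^j_f(M)=0$ for $j\neq0$, and $M^f:=H^0_f(M)$ is a $\beta\gamma$-system whose generators have conformal weights $0,\frac12,1$. The classes $s_i=[e^R_{\alpha_i}]\in M^f$, computed explicitly there, are nonzero. For principal $f$ we have $M^f=\C$.
\end{enumerate}

Thus $B$ acts on $\A^f:=H^0_f(\A)=M^f\otimes V_{\sqrt pQ}$ through $\cQ_i=\int Y(s_i\otimes e^{\sqrt p\alpha_i},z)dz$. The weight space $\A^f_\lambda$ has lowest conformal weight
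\begin{equation}\label{eq:wt}
\wt e^{-\sqrt p\lambda}=\Delta_\lambda-(\lambda,x_0)=\tfrac p2|\lambda|^2+(\lambda,p\rho-x_0).
\end{equation}
This is positive for $0\neq\lambda\in\Gamma$, since $p\rho-x_0$ is dominant. We define
\[
\FT(\g,f):=H^0(G\times_B\A^f)=\bigoplus_{\lambda\in\Gamma}L(\lambda)\otimes K^f_\lambda,\qquad K_\lambda^f:=H^0(C_\lambda(\A^f)),
\]
and drop $f$ from the notation when $f=0$. This is a vertex algebra on which $G$ acts by automorphisms. For principal $f$, the nonzero constants $s_i$ can be absorbed by conjugating with an element of $T$, and we recover the algebra $\W(p)_Q$ of \cite{FT,Su1,LS}.

\section{Screening operators in rank one}\label{sec:rank1}

We need one fact from the theory of the triplet algebra.

\begin{lemma}[{\cite{AM1}, see \cite[\S3.2]{CNS}}]\label{lem:triplet}
Let $(a,a)=2d$ with $d\in\Z_{\geq1}$, and let $\cQ=\int Y(e^a,z)dz$ act between the Fock modules $\pi_\mu$, $\mu\in\C a$. Let $n\in\Z_{\geq0}$.\\
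\textup{(1)} If $(a,\mu)=-dn$, then $\cQ^n$ is injective on $\pi_\mu$.\\
\textup{(2)} If $(a,\mu)=-dn-1$, then $\cQ^{n+1}\colon\pi_\mu\to\pi_{\mu+(n+1)a}$ is bijective.
\end{lemma}

Indeed, in the notation of \cite[\S3.2]{CNS}, the space in (2) is the weight space of weight $n+1$ in the $\mathrm{SL}_2$-module $\mathcal V_{d,s}$. The space in (1) is the weight space of weight $n$ in $\mathcal V_{1,s}$. By the Felder complex, $\mathcal V_{1,s}$ has an $\mathrm{SL}_2$-submodule whose quotient is an $\mathrm{SL}_2$-module with weights shifted by $-1$. For $d=1$ both statements follow from the level one action of $\widehat{\sll}_2$.

Part (2) of the next proposition uses the bosonization of \cite{FMS}, in the spirit of \cite{Ad} and \cite[\S2.2]{CNS}. The point is to realize the $\beta\gamma$-system as a quotient.

\begin{proposition}\label{prop:rank1}
Let $\lambda\in Q$ and $n=\lambda_i\geq0$.\\
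\textup{(1)} $\cQ_i^n$ is injective on $\A^f_\lambda$, for every $f$.\\
\textup{(2)} $\cQ_i^{n+1}\colon\A_\lambda\to\A_{\sigma_i\cdot\lambda}$ is surjective.
\end{proposition}

\begin{proof}
(1) As a vector space, $M^f$ is the polynomial ring in the modes $u_{(-m)}$, $m\geq1$, of its generators. Let $\bar s\neq0$ be the part of $s_i$ of top polynomial degree, and put $a=\sqrt p\alpha_i$. The part of $\cQ_i$ which raises the polynomial degree most is
\[
\sum_{j\geq0}\tfrac1{j!}(\partial^j\bar s)\otimes e^a_{(j)},
\]
where the first factor acts by multiplication. Among these terms, $j=0$ raises the conformal weight of the first factor least. So the leading term of $\cQ_i^n$ is $\bar s^{\,n}\otimes\cQ^n$. It is injective by Lemma \ref{lem:triplet}\,(1), because $(a,a)=2d_i$ and $(a,-\sqrt p\lambda)=-d_in$.

(2) The fields $\beta=e^R_{\alpha_i}$ and $\gamma=\pm\gamma_{\alpha_i}$ generate a rank one system $\beta\gamma\subset M$. Their modes $\beta_{(m)},\gamma_{(m)}$, $m\geq0$, act locally nilpotently on $M$ for weight reasons. Hence $M$ is a direct sum of vacuum $\beta\gamma$-modules, and we may replace $M$ by $\beta\gamma$.

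Take the lattice $\Z u\oplus\Z v$ with $(u,u)=1=-(v,v)$ and $(u,v)=0$. Put $c=u+v$ and
\[
\Pi_j=\bigoplus_{b\in\Z}\pi_{ju+bc},\qquad D=e^u_{(0)}\colon\Pi_j\to\Pi_{j+1}.
\]
By \cite{FMS}, $\beta\gamma=\Ker D|_{\Pi_0}$ with $\beta=e^c$. Since $D^2=0$ and the anticommutator of $D$ with $e^{-u}_{(-1)}$ is a nonzero scalar, $D\colon\Pi_{-1}\to\beta\gamma$ is surjective. It commutes with $Y(e^c,z)$. It therefore suffices to prove the assertion with $\beta\gamma$ replaced by $\Pi_{-1}$.

Put $a=c+\sqrt p\alpha_i$. On each Fock summand, $\cQ_i$ is up to sign the operator $\int Y(e^a,z)dz$, which acts only on the Fock factor of $\C a$. We have $(a,a)=2d_i$ and $(a,-u+bc-\sqrt p\lambda)=-d_in-1$. By Lemma \ref{lem:triplet}\,(2), $\cQ_i^{n+1}$ maps the summand $b$ bijectively onto the summand $b+n+1$.
\end{proof}

\section{Main results for $\FT(\g,f)$}\label{sec:main}

\subsection{Cohomology vanishing}

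\begin{theorem}\label{thm:van}
We have $H^j(G\times_B\A)=0$ for $j>0$. For $\lambda\in\Gamma$, the module $K_\lambda$ lies in $\KL$, has the character of $\mathbb V^k(\lambda)$, and contains $e^{-\sqrt p\lambda}$.
\end{theorem}

\begin{proof}
In this proof $\g$ acts by the zero modes of $V^k(\g)$. This action commutes with $B$. Fix $\lambda\in\Gamma$ and write $C=C_\lambda(\A)$. Each term of $C$ is a finite direct sum of modules $\A_\mu$.

\emph{Step 1: each $H^j(C)$ is a sum of finite-dimensional $\g$-modules.}
Let $P_i\supset B$ be the minimal parabolic subgroup for $\alpha_i$. For $\mu_i\geq0$, the multiplicity space in $H^\bullet(P_i\times_B\A)$ of the simple Levi module of highest weight $\mu$ is the cohomology of the two-term complex
\[
\cQ_i^{\mu_i+1}\colon\A_\mu\to\A_{\sigma_i\cdot\mu}.
\]
By Proposition \ref{prop:rank1}\,(2), $H^1(P_i\times_B\A)=0$, and the kernel has the character $\ch\A_\mu-\ch\A_{\sigma_i\cdot\mu}$. This character is $\sigma_i$-invariant, and in each conformal weight its $\h$-weights are bounded above. Hence $e_{-\alpha_i}$ acts locally nilpotently on $H^0(P_i\times_B\A)$. The same then holds on
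\[
H^j(G\times_B\A)\simeq H^j\big(G\times_{P_i}H^0(P_i\times_B\A)\big),
\]
as one sees from a \v Cech complex. This is true for every $i$, and each conformal weight space of $H^j(C)$ lies in the category $\mathcal O$ of $\g$. So these spaces are finite-dimensional.

\emph{Step 2: $H^q(\n_+,\A_\mu)=0$ for $q>0$.}
Filter $M$ by the number of $\beta$'s. This filtration is finite in each conformal weight. The associated graded space is the ring of functions on the arc space of $T^*N_+$, with $\n_+$ acting by left translations. It is thus a direct sum of copies of $\C[N_+]$, and $H^q(\n_+,\C[N_+])$ is the de Rham cohomology of an affine space.

\emph{Step 3.} We argue as in the acyclicity lemma of commutative algebra. Put $N=\dim\n_+$. The complex $C$ lives in degrees $0,\dots,N$. By Step 2, its $\n_+$-hypercohomology is $H^\bullet(C^{\n_+})$, which vanishes in degrees greater than $N$. Let $j$ be maximal with $H^j(C)\neq0$. By Step 1, $H^N(\n_+,H^j(C))\neq0$. This is the corner term of the spectral sequence $H^q(\n_+,H^{j'}(C))$, so it survives in total degree $N+j$. Therefore $j=0$.

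By the Euler--Poincar\'e principle and Weyl's character formula,
\[
\ch K_\lambda=\sum_{w\in W}(-1)^{\ell(w)}\ch\A_{w\cdot\lambda}=\ch\mathbb V^k(\lambda).
\]
In particular, $K_\lambda\subset\A_\lambda$ contains the highest weight vector $e^{-\sqrt p\lambda}$.
\end{proof}

By \cite{GK}, $V^k(\g)$ fails to be simple exactly when $r^\vee(k+h^\vee)$ is a non-negative rational number not of the form $1/m$, $m\in\Z_{\geq1}$. At our level it is therefore simple. So it embeds into $K_0$, and comparing characters gives $K_0=V^k(\g)$.

\subsection{BRST reduction}

\begin{theorem}\label{thm:BRST}
We have $H^j(G\times_B\A^f)=0$ for $j>0$, and there is a $G$-equivariant isomorphism of vertex algebras $H^0_f(\FT(\g))\simeq\FT(\g,f)$. Moreover, $\ev\colon\FT(\g,f)\to\A^f$ is injective.
\end{theorem}

\begin{proof}
The $B$-equivariant homomorphism $H^0_f(\ev)\colon H^0_f(\FT(\g))\to\A^f$ induces, by Frobenius reciprocity, a $G$-equivariant homomorphism to $\FT(\g,f)$. On multiplicity spaces it is the natural map $H^0_f(K_\lambda)\to K^f_\lambda$. By Theorem \ref{thm:van}, the finite complex
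\[
0\to K_\lambda\to C^0_\lambda(\A)\to C^1_\lambda(\A)\to\cdots
\]
is exact. By (R1) and (R2), each of its terms has BRST cohomology only in degree zero. So the complex stays exact after applying $H^0_f$. Since $H^0_f(C_\lambda(\A))=C_\lambda(\A^f)$, the first two assertions follow from \eqref{eq:bott}.

The kernel of $\ev$ is $B$-stable. If it were nonzero, it would contain a lowest weight vector. Some nonzero $B$-map $L(\lambda)\to\A^f$ would then kill the lowest weight vector of $L(\lambda)$. But such a map is nonzero on the highest weight vector. Applying Proposition \ref{prop:rank1}\,(1) along a reduced expression of the longest element shows that it is nonzero on the lowest weight vector as well.
\end{proof}

From now on we write
\[
V=\FT(\g,f)\subset\A^f,\qquad\W=V^G=\W^k(\g,f).
\]
We identify $K^f_\lambda$ with the space of $G$-highest weight vectors of weight $\lambda$ in $V$. It contains $e^{-\sqrt p\lambda}$. By \eqref{eq:wt}, $V$ is $\frac12\Z_{\geq0}$-graded with $V_0=\C\vac$.

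\subsection{Simplicity}
We use the standard fact that the ideal generated by a vector $a$ of a vertex algebra is the span of all $a_{(n)}b$. We also need the quantum Galois theory of \cite{DLM,DM}. We recall its proof, because our algebras need not be VOAs in the strict sense.

\begin{lemma}\label{lem:galois}
Let $U$ be a conformal vertex algebra of countable dimension.\\
\textup{(1)} Suppose that $U$ is simple. If $b_1,\dots,b_m\in U$ are linearly independent and $a_1,\dots,a_m\in U$ are not all zero, then $\sum_jY(a_j,z)b_j\neq0$.\\
\textup{(2)} Let $G$ act rationally on $U$, and rationally and compatibly on pairwise non-isomorphic simple $U$-modules $E^1,\dots,E^t$. Then the nonzero spaces $\Hom_G(L(\lambda),E^s)$ are simple and pairwise non-isomorphic $U^G$-modules.
\end{lemma}

\begin{proof}
By countability, simple $U$-modules have only scalar endomorphisms. So the Jacobson density theorem applies to the algebra generated by the modes.

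(1) Suppose that the sum vanishes. By locality, $\sum_jY(a_j,z)Y(u,w)b_j\in U(\!(z)\!)(\!(w)\!)$ is killed by a power of $z-w$, so it is zero. Thus $\sum_jY(a_j,z)Xb_j=0$ for every $X$ in the algebra of modes. Choosing $Xb_j=\delta_{ij}\vac$ gives $a_i=0$ for each $i$.

(2) Take finite-dimensional $G$-submodules $E'^s\subset E^s$ and $G$-maps $E'^s\to E^s$. By density, these maps are simultaneously induced by one element of the algebra of modes. By associativity \cite[Proposition 4.5.7]{LL}, this element acts on $\bigoplus_sE'^s$ as a finite sum of single modes $u_{(n)}$. Averaging over a compact form of $G$, we may assume that all these $u$ lie in $U^G$. Hence modes of $U^G$ can send a nonzero vector of one multiplicity space to any vector of that space, while killing a given vector of another multiplicity space. Both assertions follow.
\end{proof}

Equivariant $\W$-algebras were used to prove simplicity at generic levels in \cite{CN}. We combine them with a retraction argument, compare \cite[Lemmas 2.2, 4.1]{ACKLS}.

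\begin{lemma}\label{lem:Wsimple}
The vertex algebra $\W$ is simple.
\end{lemma}

\begin{proof}
Let $\mathcal D\supset V^k(\g)$ be the algebra of chiral differential operators on $G$ at level $k$. The algebra $H^0_f(\mathcal D)$ is simple by \cite[\S6]{Ar3} and \cite{ArM}.

Every vector of $\mathcal D$ generates a $\widehat\g$-module with a finite filtration by quotients of Weyl modules. Hence the Sugawara operator $L_0$ of $V^k(\g)$ acts locally finitely on $\mathcal D$, with non-negative eigenvalues. Its generalized kernel is killed by $t\g[t]$. It is also killed by $\g$, since $L_0$ acts there as a positive multiple of the Casimir element.

Choose a linear form on $\mathcal D$ which is $1$ on $\vac$ and vanishes on the other generalized eigenspaces. It vanishes on $\g[t^{-1}]\mathcal D$, so it defines a $\widehat\g$-map from $\mathcal D$ to the contragredient dual of $V^k(\g)$. Since $V^k(\g)$ is simple, this is a retraction $\mathcal D\to V^k(\g)$. It induces a $\W$-linear retraction $r\colon H^0_f(\mathcal D)\to\W$.

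If $0\neq a\in\W$, then $\vac=\sum_ja_{(n_j)}b_j$ for some $b_j\in H^0_f(\mathcal D)$. Applying $r$ shows that $a$ generates the unit ideal of $\W$.
\end{proof}

\begin{theorem}\label{thm:simple}
The vertex algebra $\FT(\g,f)$ is simple. For $\lambda\in\Gamma$, the $\W$-module $K^f_\lambda$ is simple and isomorphic to $H^0_f(\mathbb V^k(\lambda))$.
\end{theorem}

\begin{proof}
Since $V_0=\C\vac$, the sum $I$ of all proper ideals is proper, and it is $G$-stable. Suppose that $I\neq0$. Choose a basis $\{a_j\}$ of a copy of some $L(\lambda)$ in $I$, and the dual basis $\{b_j\}$ of a copy of $L(\lambda)^*$ in $V$. The coefficients of $\sum_jY(a_j,z)b_j$ lie in $I\cap\W$. They are not all zero, by Lemma \ref{lem:galois}\,(1) for the simple vertex algebra $\A^f$. This contradicts Lemma \ref{lem:Wsimple}.

Thus $V$ is simple, and each $K^f_\lambda$ is simple by Lemma \ref{lem:galois}\,(2). For $f=0$, a simple module with the character of $\mathbb V^k(\lambda)$ is a quotient of $\mathbb V^k(\lambda)$, hence isomorphic to it. Theorem \ref{thm:BRST} gives the general case.
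\end{proof}

\section{Associated variety}\label{sec:var}

\subsection{Strong generators}
Let $C_1(K^f_\lambda)$ be the span of the vectors $w_{(-n)}u$ with $w\in\W_{>0}$, $u\in K^f_\lambda$, $n\geq1$. Choose a graded complement $U_\lambda$ of it in $K^f_\lambda$. By Theorem \ref{thm:simple} and (R1), $K^f_\lambda/C_2(K^f_\lambda)\simeq\C[\Sl]\otimes L(\lambda)$. So $U_\lambda\simeq L(\lambda)$, where a vector of weight $\nu$ has conformal weight $\Delta_\lambda-(\nu,x_0)$. In particular,
\begin{equation}\label{eq:U}
\wt u\leq\Delta_\lambda+|x_0||\lambda|\qquad\text{for homogeneous }u\in U_\lambda.
\end{equation}

\begin{theorem}\label{thm:gen}
There is a finite set $\Gamma_0\subset\Gamma\setminus\{0\}$ such that $\FT(\g,f)$ is strongly generated by the strong generators of $\W$ and the spaces $L(\lambda)\otimes U_\lambda$, $\lambda\in\Gamma_0$. For $f=0$ one can take for $\Gamma_0$ the indecomposable elements of the monoid $\Gamma$.
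\end{theorem}

\begin{proof}
Let $J$ be the span of the vectors $a_{(-n)}b$ with $a,b\in V_{>0}$, $n\geq1$. It is $G$-stable. We claim that $K^f_{\lambda+\mu}\subset J$ whenever $\lambda,\mu\in\Gamma\setminus\{0\}$ satisfy
\begin{equation}\label{eq:large}
p(\lambda,\mu)\geq2|x_0|(|\lambda|+|\mu|).
\end{equation}
The vectors $a_{(m)}b$ with $a\in K^f_\lambda$, $b\in K^f_\mu$, $m\in\Z$ span a $\W$-submodule of $K^f_{\lambda+\mu}$. It contains $e^{-\sqrt p(\lambda+\mu)}$, so by simplicity it is all of $K^f_{\lambda+\mu}$. For $w\in\W_{>0}$ and $n\geq1$, the Borcherds identity gives, modulo $C_1(K^f_{\lambda+\mu})$,
\begin{align*}
(w_{(-n)}a)_{(m)}b&\equiv-\sum_{j\geq0}(-1)^{n+j}\tbinom{-n}{j}a_{(m-n-j)}w_{(j)}b,\\
a_{(m)}w_{(-n)}b&\equiv-\sum_{j\geq0}\tbinom{-n}{j}(w_{(j)}a)_{(m-n-j)}b.
\end{align*}
In both formulas, the two arguments on the right have smaller total conformal weight than those on the left. By induction, $K^f_{\lambda+\mu}$ is spanned by $C_1(K^f_{\lambda+\mu})\subset J$ and the vectors $a_{(m)}b$ with homogeneous $a\in U_\lambda$, $b\in U_\mu$. If such a vector is nonzero, then \eqref{eq:wt}, \eqref{eq:U} and $\Delta_{\lambda+\mu}=\Delta_\lambda+\Delta_\mu+p(\lambda,\mu)$ give
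\[
-m-1=\wt(a_{(m)}b)-\wt a-\wt b\geq p(\lambda,\mu)-2|x_0|(|\lambda|+|\mu|)\geq0.
\]
So it lies in $J$, which proves the claim.

The monoid $\Gamma$ is finitely generated. Hence every $\nu\in\Gamma$ is a sum $\lambda+\mu$ with $\lambda,\mu\in\Gamma$ within a bounded distance of $\nu/2$, and \eqref{eq:large} holds once $|\nu|$ is large. For $f=0$ we have $x_0=0$, and \eqref{eq:large} always holds. Therefore $V=\W+J+\sum_{\lambda\in\Gamma_0}L(\lambda)\otimes U_\lambda$ for a set $\Gamma_0$ as stated. The theorem follows by induction on the conformal weight.
\end{proof}

For $\g=\sll_2$ and $f=0$, these are the $3+9$ generators of \cite[Theorem 7.1]{CNS}.

\subsection{Two-point functions}
Let $\theta$ be the highest root, so that $L(\theta)=\g$. Fix a nonzero homogeneous $u\in K^f_\theta$. Since $V$ is simple, $a_{(n_0)}b=\vac$ for some $a\in\g\otimes u$, some homogeneous $b\in V$ and some $n_0\in\Z$. The $n_0$-th product pairs the two conformal weight spaces $G$-invariantly into $V_0=\C\vac$. Hence there is a homogeneous $v\in K^f_\theta$ such that
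\[
(X\otimes u)_{(n_0)}(X'\otimes v)=(X,X')\vac\qquad(X,X'\in\g).
\]
All higher products vanish for weight reasons. Take a basis $\{X_j\}$ of $\g$ consisting of weight vectors, of weights $\nu_j$, and the dual basis $\{X^j\}$. Put $a_j=X_j\otimes u$ and $b_j=X^j\otimes v$. Then
\begin{equation}\label{eq:Omega}
Y(a_j,z)b_j\in z^{-n_0-1}(\vac+zV[\![z]\!]),\qquad\Omega(z):=\sum_jY(a_j,z)b_j\in\W(\!(z)\!).
\end{equation}
We regard $\C(z)$ as a subfield of $\C(\!(z)\!)$.

\begin{proposition}\label{prop:key}
Let $\psi\colon V^T\to\C$ be linear with $\psi(\vac)=1$. Let $\varepsilon_\nu\in1+z\C[\![z]\!]$, $\nu\in Q$, have rational logarithmic derivatives, and suppose that
\[
\psi(Y(a,z)b)\in\varepsilon_\nu\,\C(z)\qquad\text{for all }a,b\in V\text{ of $T$-weights }\nu,-\nu .
\]
If $\psi(\Omega(z))$ is rational, then $\varepsilon_\alpha$ is rational for every root $\alpha$.
\end{proposition}

\begin{proof}
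Call $j$ and $j'$ equivalent if $\varepsilon_{\nu_j}/\varepsilon_{\nu_{j'}}$ is rational. For an equivalence class $\mathbf c$, put $F_{\mathbf c}=\sum_{j\in\mathbf c}\psi(Y(a_j,z)b_j)$. By \eqref{eq:Omega}, its leading term is $|\mathbf c|\,z^{-n_0-1}$. So $F_{\mathbf c}$ is a nonzero rational multiple of $\varepsilon_{\nu_j}$ for $j\in\mathbf c$.

Nonzero series with rational logarithmic derivatives and pairwise non-rational ratios are linearly independent over $\C(z)$, as one sees by differentiating a shortest relation. Since $\sum_{\mathbf c}F_{\mathbf c}$ is rational, every $\varepsilon_{\nu_j}$ must be rational. The $\nu_j$ include all roots.
\end{proof}

Free fields supply such functionals. As a vector space, $\A^f_0=M^f\otimes\pi$ is the polynomial ring in the modes $u_{(-n)}$, $n\geq1$, of its free generators. For a character $\varphi$ of this polynomial ring, and $u$ in the span of the generators, put
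\[
u_\varphi(z)=\sum_{n\geq1}\varphi(u_{(-n)})z^{n-1}.
\]

\begin{lemma}\label{lem:exp}
Suppose that all $u_\varphi$ are rational. Then for $a\in\A^f_\nu$ and $b\in\A^f_{-\nu}$,
\[
\varphi(Y(a,z)b)\in\exp\Big(-\sqrt p\int_0^z\nu_\varphi(t)\,dt\Big)\,\C(z).
\]
\end{lemma}

\begin{proof}
Write $Y(a,z)$ in normally ordered form. The annihilation operators, the zero modes and the lattice shift turn $b$ into Laurent polynomials in $z$ with coefficients in $\A^f_0$. What remains is multiplication by $\exp(-\sqrt p\sum_{n\geq1}\nu_{(-n)}z^n/n)$ and by finite products of derivatives of the series $\sum_{n\geq1}u_{(-n)}z^{n-1}$. Now apply $\varphi$.
\end{proof}

\subsection{Nilpotent cone}
Let $U$ be a vertex algebra containing $V^k(\g)$, and let $\psi\in X_U$ lie over $y\in\Sl\subset X_{V^k(\g)}$. Let $\psi_{\mathrm{gh}}$ be the character of $R_{F_{\mathrm{gh}}}$ which kills all ghosts. The BRST differential acts on $R_U\otimes R_{F_{\mathrm{gh}}}$ as a derivation. It maps $R_U$ and the ghosts into the ideal generated by the ghosts and the elements $u-(f,u)$, $u\in\g_{>0}$. The character $\psi\otimes\psi_{\mathrm{gh}}$ kills this ideal. So it vanishes on coboundaries and defines a point
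\begin{equation}\label{eq:point}
\psi^f\in X_{H^0_f(U)}.
\end{equation}
For $U=V^k(\g)$, this construction is the identification $\Sl=X_\W$ in (R1). Hence $\psi^f$ lies over $y$.

\begin{theorem}\label{thm:var}
The inclusion $\W\subset\FT(\g,f)$ induces an isomorphism $X_{\FT(\g,f)}\simeq\cN\cap\Sl$. In particular, $\FT(\g,f)$ is quasi-lisse.
\end{theorem}

\begin{proof}
\emph{Step 1: $X_V\to\Sl$ is a closed embedding.} This extends the nilpotency argument of \cite[\S7.1]{CNS}. Let $a\in V$ be homogeneous of $T$-weight $\nu\neq0$. Then $(a_{(-1)})^n\vac$ lies in $\A^f_{n\nu}$ and has conformal weight $n\wt a$. By \eqref{eq:wt}, it vanishes for large $n$. The nilradical of $R_V$ is $G$-stable, so it contains every nontrivial isotypic component. Thus $R_\W$ surjects onto the reduced ring of $R_V$.

\emph{Step 2: lifting a point to free fields.} Let $y\in\Sl$. The points of $X_{\A_0}$ are the characters $\varphi$ for which all $u_\varphi$ are constant. Consider those with $\varphi(\gamma_\alpha)=0$ for all $\alpha$. By \eqref{eq:wak}, they map onto $\h\oplus\n_-\subset\g=X_{V^k(\g)}$. If the image of $\varphi$ has $\h$-component $x$, then $\nu_\varphi=-\sqrt p\,(\nu,x)$ for $\nu\in\h$. Choose such a $\varphi$ whose image is conjugate to $y$. Then $y$ is nilpotent if and only if $x=0$.

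The zero modes of $V^k(\g)$ exponentiate to automorphisms of $\FT(\g)$ which commute with $G$. Composing $\ev$ with a suitable one, we obtain a $T$-equivariant embedding $\iota\colon\FT(\g)\to\A$ such that the point $\psi=\varphi\circ\iota\in X_{\FT(\g)^T}$ lies over $y$.

\emph{Step 3: $\cN\cap\Sl\subset X_V$.} If $x=0$, then $\varphi$ extends to a point of $X_\A$, using the projection of $V_{\sqrt pQ}$ onto its vacuum. So $\psi$ extends to a point of $X_{\FT(\g)}$, and \eqref{eq:point} gives a point of $X_V$ over $y$.

\emph{Step 4: $X_V\subset\cN$.} By \eqref{eq:point}, we have a point $\psi^f$ of $X_{V^T}$ over $y$. Represent $a,b\in V$ of $T$-weights $\nu,-\nu$ by cocycles $\sum_ra'_r\otimes u_r$ and $\sum_sb'_s\otimes v_s$ of the same $T$-weights in $\FT(\g)\otimes F_{\mathrm{gh}}$. Then
\[
\psi^f(Y(a,z)b)=\sum_{r,s}\varphi\big(Y(\iota a'_r,z)\iota b'_s\big)\,\psi_{\mathrm{gh}}\big(Y(u_r,z)v_s\big).
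\]
The last factors are polynomials in $z^{-1}$, because $\psi_{\mathrm{gh}}$ kills $C_2(F_{\mathrm{gh}})$. By Lemma \ref{lem:exp} for $\A$, the functional $\psi^f$ satisfies the first hypothesis of Proposition \ref{prop:key} with
\[
\varepsilon_\nu=e^{p(\nu,x)z}.
\]
Now suppose that a point $\chi\in X_V$ lies over $y$. Then $\chi$ and $\psi^f$ agree on $\W$, so $\psi^f(\Omega(z))=\sum_j\chi(Y(a_j,z)b_j)$. This is a polynomial in $z^{-1}$, since $\chi$ kills $C_2(V)$. By Proposition \ref{prop:key}, $e^{p(\alpha,x)z}$ is rational for every root $\alpha$. Hence $x=0$, and $y$ is nilpotent.

Finally, the symplectic leaves of $\cN\cap\Sl$ are the connected components of its intersections with nilpotent orbits, and these are finite in number.
\end{proof}

\begin{corollary}\label{cor:C2}
The simple VOA $\W(p)_Q$ is $C_2$-cofinite.
\end{corollary}

\begin{proof}
For principal $f$ we have $\cN\cap\Sl=\{f\}$. So $R_V$ is a finitely generated commutative algebra with a single maximal ideal, and hence is finite-dimensional.
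\end{proof}

\section{Simple $\W(p)_Q$-modules}\label{sec:mod}

In this section $f$ is principal, so that $V=\W(p)_Q\subset V_{\sqrt pQ}$ and $\W\subset\pi$. Put $\xi_0=p\rho-\rho^\vee$ and
\[
F_\xi=\pi_{(\xi_0-\xi)/\sqrt p},\qquad h_\xi=\frac{(\xi,\xi)-(\xi_0,\xi_0)}{2p}\qquad(\xi\in\h).
\]
The top vector of $F_\xi$ has conformal weight $h_\xi$. Zhu's algebra of $\W$ is $\C[\h]^W$, and it acts on this vector by evaluation at $\xi$, see \cite{Ar1}. Thus the simple positive energy $\W$-modules are the highest weight modules $\mathbf L(\xi)$, $\xi\in\h/W$.

Let $P^\vee$ be the coweight lattice. For $\xi\in P^\vee$, the space $\mathcal V_\xi=\bigoplus_{\lambda\in Q}F_{\xi+p\lambda}$ is a simple $V_{\sqrt pQ}$-module. Define
\[
\Xi=\{\xi'+p\mu\mid\xi'\in P^\vee,\ 0\leq(\xi',\alpha_i)<d_i,\ \mu\in P_+\text{ minuscule or zero}\}.
\]
This set consists of $|P/Q|\prod_id_i=[P^\vee:pQ]$ dominant coweights.

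\begin{theorem}\label{thm:class}
For each $\xi\in\Xi$ there is a simple $\W(p)_Q$-module on whose top Zhu's algebra of $\W$ acts by evaluation at $\xi$. Its lowest conformal weight is $h_\xi$. These modules form a complete list of inequivalent simple $\W(p)_Q$-modules, and each is a subquotient of a simple $V_{\sqrt pQ}$-module.
\end{theorem}

\subsection{Integrality}
By Corollary \ref{cor:C2} and \cite{Z,ABD}, $V$ has finitely many simple modules, and all of them are ordinary. Let $E$ be one of them. The connected group $G$ preserves each maximal ideal of the finite-dimensional Zhu algebra of $V$. So it acts projectively on the top of $E$. As $G$ is simply connected, this lifts to a linear action, which extends to $E$ by the functoriality of Zhu's correspondence. Write $E=\bigoplus_\lambda L(\lambda)\otimes E^{(\lambda)}$. By Lemma \ref{lem:galois}\,(2), each nonzero $E^{(\lambda)}$ is some $\mathbf L(\xi)$, and
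\begin{equation}\label{eq:distinct}
\text{distinct pairs }(E,\lambda)\text{ give distinct }\xi\in\h/W.
\end{equation}

\begin{lemma}\label{lem:int}
If $E^{(\lambda)}\simeq\mathbf L(\xi)$, then $\xi\in P^\vee$ and $E$ is a subquotient of $\mathcal V_\xi$.
\end{lemma}

\begin{proof}
For $u\in\pi$, let $\varphi(u)$ be the diagonal matrix coefficient of $Y(u,1)$ at the top vector of $F_\xi$. Only zero modes of the Heisenberg fields contribute. Hence $\varphi$ is a character of the polynomial ring $\pi$, with
\[
\nu_\varphi(z)=\frac{(\nu,\xi_0-\xi)}{\sqrt p\,(1+z)}.
\]
By Lemma \ref{lem:exp}, $\varphi$ satisfies the first hypothesis of Proposition \ref{prop:key} with $\varepsilon_\nu=(1+z)^{(\nu,\xi-\xi_0)}$.

Let $m\in E$ be the top vector of a copy of $\mathbf L(\xi)$, and let $m'$ be a homogeneous linear form with $\langle m',m\rangle=1$. Then $\varphi(w)=\langle m',Y(w,1)m\rangle$ for $w\in\W$. Therefore
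\[
\varphi(\Omega(z))=\sum_j\langle m',Y(Y(a_j,z)b_j,1)m\rangle,
\]
which is rational because $E$ is a $V$-module. Proposition \ref{prop:key} gives $(\alpha,\xi-\xi_0)\in\Z$ for all roots $\alpha$. Since $\xi_0\in P^\vee$, we get $\xi\in P^\vee$.

The $V$-submodule of $\mathcal V_\xi$ generated by the top vector of $F_\xi$ has a simple quotient. This quotient is semisimple over $\W$ and contains a highest weight vector of weight $\xi$, so it contains $\mathbf L(\xi)$. By \eqref{eq:distinct} it is $E$.
\end{proof}

\subsection{Classification}
For each simple module $E$, fix a nonzero homogeneous $G$-highest weight vector $m\in E$, of weight $\lambda_E$.

\begin{lemma}\label{lem:growth}
For $0\neq\lambda\in\Gamma$, the space $E^{(\lambda+\lambda_E)}$ contains a nonzero vector of conformal weight at most $\frac p2|\lambda|^2+O(|\lambda|)$.
\end{lemma}

\begin{proof}
We have $L_1V_1=0$, because $L_1$ commutes with $G$ and $V_1^G=0$. So the simple VOA $V$ has a nondegenerate invariant bilinear form \cite{Li}, and this form is $G$-invariant. The vector $a=e^{-\sqrt p\lambda}$ is primary, of conformal weight $\Delta=\frac p2|\lambda|^2+O(|\lambda|)$. Put $N=2\Delta-1$. By nondegeneracy, there is $b\in V_\Delta$ of $T$-weight $-\lambda$ with $a_{(N)}b=\vac$, and all higher products vanish. For every $t\in\Z$, the Borcherds identity gives
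\begin{equation}\label{eq:window}
\mathrm{id}_E=\sum_{j=0}^N(-1)^j\tbinom Nj\,[a_{(N-1-t-j)},b_{(t+j)}].
\end{equation}
By Lemma \ref{lem:int}, $m$ lifts to a homogeneous vector $\tilde m$ in a finite sum of Fock modules $F_\xi$, independent of $\lambda$. Then $b_{(n)}\tilde m$ lies in the sum of the $F_{\xi-p\lambda}$, whose lowest conformal weights are $\frac p2|\lambda|^2+O(|\lambda|)$. Its own conformal weight is $\Delta+\wt m-n-1$. Hence there is $t=O(|\lambda|)$ with $b_{(n)}m=0$ for all $n\geq t$.

By \eqref{eq:window}, $a_{(n)}m\neq0$ for some $n\geq-1-t$. This is a $G$-highest weight vector of weight $\lambda+\lambda_E$, and its conformal weight is at most $\Delta+\wt m+t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $\mathsf n$ be the number of simple modules. By Lemmas \ref{lem:int} and \ref{lem:growth}, there is a constant $c$ such that $E^{(\lambda+\lambda_E)}\simeq\mathbf L(\xi)$ with $\xi\in P^\vee_+$ and $|\xi|\leq p|\lambda|+c$, for every $E$ and every $\lambda\in\Gamma$. By \eqref{eq:distinct},
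\[
\mathsf n\cdot\#\{\lambda\in\Gamma\mid|\lambda|\leq R\}\leq\#\{\xi\in P^\vee_+\mid|\xi|\leq pR+c\}.
\]
Both sides count lattice points in the dominant cone. Letting $R\to\infty$ gives $\mathsf n\leq[P^\vee:pQ]=|\Xi|$.

Now let $\xi=\xi'+p\mu\in\Xi$. Make $\mathcal V_\xi=\bigoplus_{\lambda\in\mu+Q}F_{\xi'+p\lambda}$ a $B$-module, with $F_{\xi'+p\lambda}$ of $T$-weight $\lambda$ and $\n_-$ acting by the $\cQ_i$. The Serre relations hold because the vectors $\cQ_i^nS_j$ in the proof of Lemma \ref{lem:B} vanish. Then $H^0(G\times_B\mathcal V_\xi)$ is a $V$-module. By \eqref{eq:H0}, the multiplicity space of $L(\lambda)$ in it is the joint kernel of the $\cQ_i^{\lambda_i+1}$ on $F_{\xi'+p\lambda}$.

This kernel contains the top vector, because the $\cQ_i$ preserve conformal weights and
\[
h_{\xi'+p(\sigma_i\cdot\lambda)}-h_{\xi'+p\lambda}=(\lambda_i+1)\big(d_i-(\xi',\alpha_i)\big)>0.
\]
For dominant $\lambda\neq\mu$ in $\mu+Q$, the difference $\lambda-\mu$ is a sum of positive roots, so $h_{\xi'+p\lambda}>h_\xi$. Thus the top of $H^0(G\times_B\mathcal V_\xi)$ is $L(\mu)$ tensored with the top of $F_\xi$, and Zhu's algebra of $\W$ acts on it by evaluation at $\xi$. A simple submodule of this top over Zhu's algebra of $V$ gives the required simple $V$-module.

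Distinct elements of $\Xi$ are not $W$-conjugate, so these $|\Xi|$ modules are inequivalent. By the bound on $\mathsf n$ there are no others. The last assertion is Lemma \ref{lem:int}.
\end{proof}

\begin{example}
For $\g=\sll_2$ we recover the $2p$ simple modules of \cite{AM1}. For $\g=\mathfrak{sp}_{2n}$, $n\geq2$, and $p=2$, we have $\Xi=\{0,\,2\varpi_1,\,\xi_0,\,\xi_0+2\varpi_1\}$. The lowest conformal weights are $-\frac n8$, $\frac{4-n}8$, $0$ and $1$. They agree with those found in \cite{Ab} for the even part of $n$ pairs of symplectic fermions.
\end{example}

\end{document}
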